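\documentclass[10pt,twoside]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\def\leq{\leqslant}
\def\geq{\geqslant}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\vol{\operatorname{vol}}
\def\dist{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}[section]

\begin{document}
\title{On the Complexity of Conformal Piecewise Contracting Maps\\ with Arbitrary Real Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the number of itineraries of piecewise affine maps which neither expand distances nor distort angles. This class contains the conformal piecewise contractions and the piecewise isometries, and it is known to have zero entropy. We show that, in every dimension and for every value of the parameters, the number of itineraries of length $n$ is at most $\exp(Cn^{1-c})$. The exponent $c>0$ is explicit, and depends only on the dimension and on the transcendence degree of the parameters. A bound of the same form holds for the billiard in every polyhedron. Then, we show that the transcendence degree cannot be removed from the statement: in dimension $12$, and for any $\epsilon>0$, there are conformal piecewise contractions with more than $\exp(n^{1-\epsilon})$ itineraries for infinitely many $n$. Finally, we estimate the size of the attractor. Without any conformality, we prove that the attractor of a piecewise affine contraction of $\R^d$, $d\geq2$, has dimension at most $d-2$, and that this bound is attained.
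\end{abstract}

\section{Introduction}

Many models of dissipative systems with switches, such as discrete time regulatory networks \cite{CFLM}, are piecewise affine contractions. In these systems, nearby orbits can only be separated by the discontinuities. The basic measure of this effect is the complexity $p(n)$, which counts the itineraries of length $n$. It bounds the number of periodic orbits of period $n$ and it controls the size of the attractor.

The typical behaviour is now rather well understood. Asymptotic periodicity has been proved for typical piecewise contractions of the interval \cite{NPR} and, under suitable hypotheses, in larger dimensions \cite{GP,JL}. Much less is known about what holds for \emph{every} map. On the interval, injective maps have an eventually affine complexity \cite{CGM}, and attractors of dimension zero are obtained in \cite{CV}. For regulatory networks, Lima and Ugalde \cite{LU} proved a polynomial bound when the contraction is strong enough. On the other hand, Kruglikov and Rypdal \cite{KR1} found a piecewise affine contraction with exponential complexity. Catsigeras, Guiraud, Meyroneinc and Ugalde \cite{CGMU} constructed one in $\R^3$ whose attractor is an interval, and they asked which conditions on a piecewise affine contraction impose a given topology and complexity on its asymptotic dynamics.

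Both examples expand angles. When angles are preserved, the complexity is sub-exponential. This was proved by Katok \cite{K1} for polygonal billiards, by Gutkin and Haydn \cite{GH} for polygon exchanges, by Buzzi \cite{Bu} for piecewise isometries in any dimension, by Kruglikov and Rypdal \cite{KR2} for conformal piecewise contractions, and by B\'edaride \cite{Be} for billiards in convex polyhedra. These proofs give no rate, and Katok \cite{K2} asked for an effective one in the case of billiards. Rates have been obtained for typical parameters. Scheglov \cite{S1,S2} proved the bound $\exp(n^\epsilon)$ for almost every triangle, and Kr\"uger, Nogueira and Troubetzkoy \cite{KNT} proved a polynomial bound along a subsequence for generic polygons. The obstacle is of an arithmetic nature. The distances between the iterated discontinuities are values of polynomials in the parameters, and for Liouville-like parameters they can be smaller than any prescribed function of time. Scheglov's arguments discard such parameters.

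In the present paper, we give a rate which holds for all the parameters and in all dimensions: $p(n)\leq\exp(Cn^{1-c})$. We do not bound the small distances from below. We use instead that they have few different orders of magnitude, however small they are. We also show that Liouville-like parameters do change the answer, since in a fixed dimension they allow exponents arbitrarily close to $1$.

Section \ref{SECDEF} contains the definitions. In Section \ref{SECUP}, we state the upper bound and we apply it to piecewise isometries and billiards. Section \ref{SECLOW} is devoted to the role of the transcendence degree. In Section \ref{SECATT}, we estimate the dimension of the attractor, with and without conformality. After some concluding remarks, the longer proofs are given in the Appendix.

\section{Definitions}\label{SECDEF}

\begin{definition}\label{DEFPWA}
{\bf Piecewise affine map.} Let $X_1,\dots,X_N$ be pairwise disjoint, non-empty, bounded open subsets of $\R^d$, whose boundaries lie in finitely many hyperplanes, called the \emph{walls}. Let $X=\bigcup_i\overline{X_i}$. A map $f:X\to X$ is \emph{piecewise affine} if it coincides on each piece $X_i$ with an invertible affine map $f_i$, called a \emph{branch}. It is \emph{piecewise contracting} if all its branches are $\lambda$-Lipschitz for some $\lambda<1$.
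\end{definition}

\noindent The images of the pieces may overlap. The values of $f$ outside the pieces play no role.

\begin{definition}
{\bf Weakly conformal map.} A finite family of affine maps $f_i(x)=r_iM_ix+b_i$ is \emph{weakly conformal} if $0<r_i\leq1$ for all $i$, and if there is $B\geq1$ such that any product $M$ of $n\geq1$ of the matrices $M_i$ satisfies
\[
\|M\|\leq Bn^B\quad\text{and}\quad\|M^{-1}\|\leq Bn^B.
\]
A piecewise affine map is weakly conformal if its branches form such a family. Its \emph{transcendence degree} $\tau$ is that of the field generated over $\mathbb{Q}$ by the $r_i$, the entries of the $M_i$ and of the $b_i$, and the coefficients of given equations of the walls.
\end{definition}

\noindent The main case is that of orthogonal matrices $M_i$, which gives the conformal piecewise contractions and the piecewise isometries. The number $\tau$ is always finite.

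\begin{definition}
{\bf Complexity $p(n)$ and attractor $\Lambda$.} The \emph{cylinder} of a word $i_0\dots i_{n-1}$ is the open set of the points $x$ such that $f^k(x)\in X_{i_k}$ for all $k<n$. The word is an \emph{itinerary} if its cylinder is non-empty, and $p(n)$ is the number of itineraries of length $n$. An \emph{atom} of generation $n$ is the closure of the image by $f^n$ of such a cylinder. If $\Lambda_n$ denotes the union of these atoms, the \emph{attractor} is $\Lambda=\bigcap_n\Lambda_n$.
\end{definition}

\noindent These are the atoms and the attractor of \cite{CGMU}. Our upper bound remains true when the branch to be applied depends on the whole past, which motivates the last definition.

\begin{definition}
{\bf Strategy.} Consider a weakly conformal family of affine maps of $\R^d$, a finite set of non-constant affine functions, called \emph{tests}, and a closed cube $Q$. A \emph{strategy} associates with each finite sequence of signs a map of the family and a test. Starting from $x_0\in Q$, at step $t\geq1$ it chooses the pair $(f_i,\phi)$ associated with $s_1\dots s_{t-1}$, and sets $x_t=f_i(x_{t-1})$ and $s_t=\operatorname{sign}\phi(x_t)$. A sequence in $\{-1,+1\}^n$ is \emph{realized} if it is obtained from some $x_0\in Q$. The transcendence degree is defined as above, with the tests in place of the walls.
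\end{definition}

\section{On the growth of the complexity}\label{SECUP}

For $d\geq1$ and $\tau\geq0$, we let
\begin{equation}\label{EXPO}
D:=(d+1)^{d(d+1)}\quad\text{and}\quad c(d,\tau):=\tfrac12\,(4\tau+7)^{-(2d+1)D(D+1)}.
\end{equation}
Our main result is the following.

\begin{theorem}\label{MAIN}
Let $f$ be a weakly conformal piecewise affine map in dimension $d$, with transcendence degree $\tau$. Then there is $C>0$ such that
\[
p(n)\leq\exp\big(Cn^{1-c(d,\tau)}\big)\qquad\forall\,n\geq1.
\]
\end{theorem}

\noindent There is no hypothesis of genericity, of injectivity or of strong contraction. For instance, the theorem applies to the networks of \cite{CFLM,LU} for every contraction rate in $(0,1)$ and all thresholds. It is a consequence of a more general statement.

\begin{theorem}\label{STRAT}
Given a weakly conformal family, a set of tests and a cube in $\R^d$, with transcendence degree $\tau$, there is $C>0$ such that any strategy realizes at most $\exp(Cn^{1-c(d,\tau)})$ sequences of length $n$.
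\end{theorem}

\noindent We prove Theorem \ref{STRAT} in Section \ref{PROOFSTRAT}. If many sequences are realized, then along one of them the volume of the set of compatible initial conditions is halved very often. This volume can be expressed by determinants. We show that, when only few orders of magnitude are available to the nearby tests, these determinants cannot keep producing smaller values.

\begin{proof}[Proof of Theorem \ref{MAIN}]
Add the identity to the branches, take a cube containing $X$, and take as tests the equations of the $W$ walls. A set on which all the tests have prescribed non-zero signs is convex and does not meet the boundary of any piece. It is thus either contained in a single piece or disjoint from all of them. Consider the strategy which performs the $W$ tests, applies the branch of the piece so determined, and starts again. A non-empty cylinder is open, so it contains a point for which none of the first $Wn$ tests vanishes. The signs of this point determine its itinerary. Hence $p(n)$ is at most the number of realized sequences of length $Wn$.
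\end{proof}

For isometries, the walls may be curved. By a polyhedron we mean a finite union of compact convex polytopes with non-empty interior. A billiard orbit is regular if it starts in the interior and meets the boundary only by transversal reflections in the relative interior of faces of codimension one.

\begin{corollary}\label{BILL}
In each of the following cases, there are $C,c>0$ such that $p(n)\leq\exp(Cn^{1-c})$ for all $n\geq1$.

\noindent 1) The branches of $f$ are isometries and its pieces are bounded open semi-algebraic sets.

\noindent 2) The quantity $p(n)$ is the number of sequences of $n$ faces successively hit by the regular orbits of the billiard in a polyhedron of $\R^d$.
\end{corollary}

\begin{proof}
First note that Theorem \ref{STRAT} applies, with another exponent, to the strategies which apply finitely many isometries and test finitely many non-zero polynomials, say of degree at most $\delta$. Indeed, let $V(x)$ be the vector of the monomials of degree at most $\delta$ in $x$. The tests are non-zero linear forms in $V(x)$, and any isometry $g$ satisfies $V\circ g=M_gV$ for a matrix $M_g$. If $g$ is a product of $n$ of our isometries, then $|g(0)|=O(n)$, so $M_g$ and $M_g^{-1}$ have norm $O(n^\delta)$. The resulting linear maps form a weakly conformal family.

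1) The signs of finitely many polynomials determine the piece containing a point, and we conclude as for Theorem \ref{MAIN}.

2) Choose distinct hyperplanes $H_j=\{\langle u_j,x\rangle=c_j\}$ such that the polyhedron and its faces are unions of cells of their arrangement. Describe the current segment of an orbit by a pair $(x,v)\in\R^{2d}$ such that the particle is at $x+tv$ at time $t$. The initial pairs can be taken in a bounded set, and a reflection in $H_j$ acts on $(x,v)$ by an isometry of $\R^{2d}$. Let $\alpha_j=c_j-\langle u_j,x\rangle$ and $\beta_j=\langle u_j,v\rangle$. The signs of the non-zero polynomials $\alpha_j$, $\beta_j$ and $\alpha_j\beta_k-\alpha_k\beta_j$, $j\neq k$, determine the order of $0$ and of the crossing times $\alpha_j/\beta_j$, and the cells successively visited by the line. Together with the last face hit, they determine the next one. This defines a strategy. As the initial pairs with a given sequence of faces form an open set, we conclude as before.
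\end{proof}

\noindent Point 2) gives an effective estimate of the kind asked for in \cite{K2}, for every polyhedron in every dimension. We do not expect it to be sharp in the plane, where it is weaker than Scheglov's bound on the triangles that he considers.

\section{Complexity and transcendence degree}\label{SECLOW}

One may think that $\tau$ appears in Theorem \ref{MAIN} only because of our method. The next theorem shows that no exponent depending on the dimension alone exists.

\begin{theorem}\label{LOW}
There is an absolute constant $C_0$ with the following property. For any integer $\kappa\geq3$ and any $\lambda\in(0,1]$, there is a piecewise affine map of a cube of $\R^{12}$, whose branches are similarities of ratio $\lambda$, such that $\tau\leq\kappa+C_0$ and
\[
p(n)>\exp\big(n^{1-C_0/\kappa}\big)\quad\text{for infinitely many } n.
\]
\end{theorem}

\noindent We prove Theorem \ref{LOW} in Section \ref{PROOFLOW}. The map performs a binary search among about $L^{\kappa-1}$ orders of magnitude. These are the monomials of degree $L$ in $\kappa$ very small angles, and each of them is produced in a time $L^{O(1)}$ whose exponent does not depend on $\kappa$.

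Let $\gamma(\tau)$ be the supremum of $\limsup_n\log\log(p(n)+2)/\log n$ over the conformal piecewise contractions in dimension $12$ with transcendence degree at most $\tau$. Theorems \ref{MAIN} and \ref{LOW} give a constant $C$ such that
\[
1-\frac{C}{\tau}\leq\gamma(\tau)\leq1-\frac1{\tau^{C}}\qquad\text{for all large }\tau.
\]
The same is true for piecewise isometries. Thus every such map has a growth exponent smaller than $1$, and nothing better can be said of the class as a whole.

\section{Dimension of the attractor}\label{SECATT}

Let $\mathcal{N}(\epsilon)$ be the least number of sets of diameter at most $\epsilon$ needed to cover $\Lambda$. If $f$ is piecewise contracting, then $\Lambda$ is covered by at most $p(n)$ atoms of diameter at most $\lambda^n\operatorname{diam}X$. Theorem \ref{MAIN} has therefore the following consequence, which quantifies the vanishing of the dimension that follows from \cite{KR2,CGMU}.

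\begin{corollary}
For a weakly conformal piecewise contracting map, there is $C>0$ such that $\log\mathcal{N}(\epsilon)\leq C|\log\epsilon|^{1-c(d,\tau)}$ for all $\epsilon\in(0,1/2)$.
\end{corollary}

Without conformality the complexity can be exponential. It was shown in \cite{CGMU} that the attractor still has zero Lebesgue measure. In fact, it always has codimension at least two.

\begin{theorem}\label{DIM}
The attractor of any piecewise affine and piecewise contracting map in $\R^d$ has upper box dimension at most $\max\{d-2,0\}$. In particular, it is totally disconnected if $d\leq2$.
\end{theorem}

\noindent We prove Theorem \ref{DIM} in Section \ref{PROOFDIM}, by refining the multiplicity argument of \cite{Bu,KR2}. It shows that the map of \cite[Example 5.1]{CGMU}, whose attractor is an interval of $\R^3$, is extremal: it has no analogue in the plane, and no attractor in $\R^3$ has a larger dimension. That example extends to any $d\geq3$.

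\begin{example}
Cut the triangle $T$ with vertices $(0,0)$, $(1,0)$ and $(0,1)$ into $2^{d-2}$ triangles $T_v$, $v\in\{0,1\}^{d-2}$, by rays issued from the origin. Let $g_v$ be a linear map sending $T_v$ onto $\alpha T$. On the interior of $T_v\times[0,1]^{d-2}$, let $f(x,z)=(g_v(x),(z+v)/2)$. For small $\alpha>0$ this map is piecewise contracting. Its atoms of generation $n$ are the products of $\alpha^nT$ with all the dyadic cubes of side $2^{-n}$. Hence $\Lambda=\{(0,0)\}\times[0,1]^{d-2}$.
\end{example}

\section{Concluding Remarks}

For piecewise affine contractions, the distortion of angles separates two regimes. Without it, the complexity is at most a stretched exponential, for all the parameters. With it, the complexity can be exponential and the attractor can reach the dimension $d-2$, but not more.

Several questions remain open. The exponent \eqref{EXPO} is very small, and we have not tried to optimize it. It would be interesting to know whether $1-\gamma(\tau)$ is of order $1/\tau$. The lower bound of Theorem \ref{LOW} is obtained along a subsequence, and we do not know whether it can be achieved by invertible maps or in the plane. Finally, the proof of Theorem \ref{DIM} uses that distinct walls are never tangent, so it does not apply to curved discontinuities.

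\appendix
\section{Appendix}

\subsection{Orders of magnitude of polynomial values}

The length of a polynomial is the sum of the absolute values of its coefficients.

\begin{lemma}\label{SCALES}
Let $\theta$ be a finite tuple of real numbers generating a field of transcendence degree $\tau$. There is $C>0$ such that, for any integer $m\geq1$, the numbers $\log|P(\theta)|$ can be covered by $Cm^{2\tau+1}$ unit intervals. Here $P$ ranges over the integer polynomials of degree at most $m$ and length at most $e^m$ such that $P(\theta)\neq0$.
\end{lemma}

\begin{proof}
Let $\xi=(\xi_1,\dots,\xi_\tau)$ be a transcendence basis of $\mathbb{Q}(\theta)$, and let $\beta_1=1,\beta_2,\dots$ be a basis of $\mathbb{Q}(\theta)$ over $\mathbb{Q}(\xi)$. There is a non-zero $\Delta\in\Z[\xi]$ such that each $\Delta\theta_i\beta_j$ is a combination of the $\beta_k$ with coefficients in $\Z[\xi]$. By induction on the degree of the monomials, $\Delta^mP(\theta)$ is an integer combination of the numbers $\xi^\alpha\beta_k$ with $|\alpha|\leq Cm$, and the coefficients are bounded by $H=e^{Cm}$. There are $r=O(m^\tau)$ such numbers.

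By Cramer's rule, any $r+1$ values $P_0(\theta),\dots,P_r(\theta)$ satisfy a non-trivial linear relation with integer coefficients bounded by $r!\,H^r$. Let $K=(r+1)!\,H^r$. We cannot have $|P_i(\theta)|>K|P_{i+1}(\theta)|>0$ for all $i<r$, since the first non-zero term of the relation would exceed the sum of the others. Choosing intervals greedily from the top, we cover our numbers by $r$ intervals of length $\log K=O(m^{\tau+1})$.
\end{proof}

\subsection{Linear forms along sequences with few scales}

A \emph{window} of length $m$ is a set of $m$ consecutive integers. Let $T$ be a finite set of integers, and let $E$ be a real vector space of dimension at most $D$. Suppose that each $t\in T$ is given a vector $w_t\in E$ and a Euclidean norm $\|\cdot\|_t$ on $E$, with distance $\dist_t$. Let $A$ and $\mu$ be positive integers. We say that $(w_t)$ has \emph{few scales from $\mu$} if, for each integer $m\geq\mu$, the finite numbers among the
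\begin{equation}\label{FEW}
\log\dist_t\big(w_s,\operatorname{span}\{w_u:u\in S\}\big),\qquad\{t,s\}\cup S\subset T\text{ lying in some window of length }m,
\end{equation}
can be covered by $m^A$ unit intervals. The set $S$ may be empty. This property passes to the subsets of $T$.

The next lemma is the key point of the paper. Note that nothing is assumed about the coefficients of the form $y$.

\begin{lemma}\label{KEY}
Let $q\geq2$ and $\mu\geq\max\{2,D^2\}$ be integers. Suppose that $\|\cdot\|_t$ is non-increasing in $t$ and that $(w_t)$ has few scales from $\mu$. Suppose also that $T$ lies in a window of length $\mu^{q^D}$ and contains at least a proportion $1/\mu$ of it. Let $y$ be a linear form on $E$ which vanishes on no $w_t$. Then there are an integer $m\geq\mu$ with $m^q\leq\mu^{q^D}$, and a set $T'\subset T$ lying in a window of length $m^q$, such that $\#T'\geq m^{q-A-3}$ and
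\[
|y(w_{s'})|\geq m^{-C}\,|y(w_s)|\qquad\text{for all }s<s'\text{ in }T'.
\]
The constant $C$ depends only on $D$ and $q$. If the norms do not depend on $t$, the lemma also holds with $s>s'$ in place of $s<s'$.
\end{lemma}

\begin{proof}
The last assertion follows from the first by reversing time. Let $a_s=w_s/y(w_s)$. For a non-empty $J\subset T$ and $t\in T$, let $\sigma_1^t(J)\geq\sigma^t_2(J)\geq\dots$ be the singular values of the operator
\[
U_J:E^*\to\R^J,\qquad z\mapsto(z(a_s))_{s\in J},
\]
where $E^*$ has the norm dual to $\|\cdot\|_t$. They are non-decreasing in $J$ and non-increasing in $t$. In steps 1) and 2), the time $t$ is fixed and omitted from the notation.

{\bf 1)} We claim that, if $\sigma_k(J)>0$, there are $s\in J$ and $S\subset J$ such that $\delta:=\dist(a_s,\operatorname{span}\{a_u:u\in S\})$ satisfies
\begin{equation}\label{SING}
(\#J)^{-1/2}\,\sigma_k(J)\leq\delta\leq(\#J)^{(k-1)/2}\,\sigma_k(J).
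\end{equation}
Choose $S$ with $k-1$ elements so that the volume $v$ of the parallelepiped spanned by the $a_u$, $u\in S$, is maximal. Then choose $s$ so that $\delta$ is maximal. Projecting all the vectors on the span of these $a_u$ changes $U_J$ into an operator of rank less than $k$, at distance at most $(\#J)^{1/2}\delta$. This gives the first inequality. For the second, we have $v\delta\leq\sigma_1\cdots\sigma_k$, while $\sigma_1\cdots\sigma_{k-1}\leq(\#J)^{(k-1)/2}v$ by the Cauchy--Binet formula.

{\bf 2)} Let $m_i=\mu^{q^i}$ for $0\leq i\leq D$. Cut the window containing $T$ into consecutive blocks of length $m_i$, called blocks of level $i$. These partitions are nested. Let $J_i$ be the intersection of $T$ with the block of level $i$ containing $t$. We claim that, for some $i<D$ and some indices $k,k'$,
\begin{equation}\label{STAB}
0<\sigma_k(J_i)\leq\sigma_{k'}(J_{i+1})\leq C\,m_{i+1}^{1/2}\,\sigma_k(J_i).
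\end{equation}
Let $y_{i,l}$ be the coordinates of $y$ in an orthonormal basis of singular vectors of $U_{J_i}$. As $U_{J_i}y=(1,\dots,1)$, we have
\begin{equation}\label{PARS}
\sum_ly_{i,l}^2\,\sigma_l(J_i)^2=\#J_i\in[1,m_i].
\end{equation}
Let $\eta_i=(2\sqrt D)^{-i-1}$. By \eqref{PARS}, there is a largest index $k_i$ such that $|y_{i,k_i}|\,\sigma_{k_i}(J_i)\geq\eta_i$. The $D+1$ indices $k_0,\dots,k_D$ cannot be strictly increasing, so $k':=k_{i+1}\leq k_i=:k$ for some $i<D$. The first two inequalities of \eqref{STAB} follow, by monotonicity of the singular values.

Let $z$ be the projection of $y$ on the first $k'$ singular vectors of $U_{J_{i+1}}$. By \eqref{PARS} and the maximality of $k'$,
\[
\|z\|\leq\frac{m_{i+1}^{1/2}}{\sigma_{k'}(J_{i+1})}\qquad\text{and}\qquad|U_{J_i}(y-z)|\leq|U_{J_{i+1}}(y-z)|\leq\sqrt D\,\eta_{i+1}=\frac{\eta_i}2.
\]
Taking the coordinate along the $k$-th singular vector of $U_{J_i}$, we obtain $\sigma_k(J_i)\|z\|\geq\eta_i/2$. This gives the last inequality of \eqref{STAB}.

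{\bf 3)} By \eqref{SING} and \eqref{STAB}, each $t\in T$ has a label $(i,k')$ and an element $s(t)\in J_i$ such that
\begin{equation}\label{ANCHOR}
m_i^{-C}\,\frac{\pi(t)}{\sigma^t_{k'}(J_{i+1})}\leq|y(w_{s(t)})|\leq m_i^{C}\,\frac{\pi(t)}{\sigma^t_{k'}(J_{i+1})}.
\end{equation}
Here $\pi(t)=\delta\,|y(w_{s(t)})|$, so that $\log\pi(t)$ is one of the numbers \eqref{FEW} with $m=m_i$.

Some label $(i,k')$ is shared by a proportion at least $D^{-2}$ of $T$. Let $m=m_i$. Some block of level $i+1$ contains at least $m^q/(\mu D^2)\geq m^{q-2}$ times with this label, and these times meet at least $m^{q-3}$ blocks of level $i$. Keep one time in each of these blocks. Among them, at least $m^{q-A-3}$ have $\log\pi(t)$ in the same unit interval. For these times the set $J_{i+1}$ is the same, $\sigma^t_{k'}(J_{i+1})$ is non-increasing in $t$, and $s(t)$ is increasing in $t$. By \eqref{ANCHOR}, the set $T'$ of the corresponding $s(t)$ has the required properties.
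\end{proof}

\subsection{Proof of Theorem \ref{STRAT}}\label{PROOFSTRAT}

We use the quantitative Helly theorem of B\'ar\'any, Katchalski and Pach \cite{BKP}: \emph{there is $\Gamma=\Gamma(d)\geq1$ such that, if finitely many closed half-spaces of $\R^d$ have an intersection of volume $v\in(0,\infty)$, then at most $2d$ of them have an intersection of volume at most $\Gamma v$.}

Let $D$ be as in \eqref{EXPO}, and set
\[
A=4\tau+3,\qquad a=A+3,\qquad q=a(a+1)^D,\qquad R=q^D,\qquad c_0=R^{-(2d+1)}.
\]
Then $c_0\geq2c(d,\tau)$. It is enough to consider large $n$. The constants $C$, and the meaning of ``large'', depend only on the maps, the tests and the cube $Q$.

{\bf 1) Encoding the sequences.} Consider a realized sequence $s_1\dots s_n$. Let $g_t$ be the composition of the first $t$ maps chosen by the strategy, $\rho_t$ the product of their ratios $r_i$, and $\phi_t$ the test chosen at step $t$. Define the affine functions
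\[
\ell_t=s_t\,\rho_t^{-1}\,\phi_t\circ g_t.
\]
They are all positive on a subset of $Q$ of positive volume. We give the \emph{date} $t$ to $\ell_t$. We write $Q=\{\ell\geq0\ \ \forall\,\ell\in\mathcal{B}_0\}$, where $\mathcal{B}_0$ is a set of $2d$ affine functions, to which we give the date $-n$. For a set $\mathcal{B}$ of dated functions, let $P(\mathcal{B})=\{\ell\geq0\ \ \forall\,\ell\in\mathcal{B}\}$.

We define inductively the \emph{update} times. Let $u$ be the last update before $t$, or $u=0$ if there is none. Then $t$ is an update if
\[
\vol P(\mathcal{B}_u\cup\{\ell_{u+1},\dots,\ell_t\})\leq\frac1{2\Gamma}\vol P(\mathcal{B}_u).
\]
In this case we choose, by a fixed rule, a set $\mathcal{B}_t\subset\mathcal{B}_u\cup\{\ell_{u+1},\dots,\ell_t\}$ of at most $2d$ functions such that
\begin{equation}\label{HALF}
0<\vol P(\mathcal{B}_t)\leq\tfrac12\vol P(\mathcal{B}_u).
\end{equation}
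This is possible by the Helly theorem. By construction, if $t_1\leq t$ are updates, then
\begin{equation}\label{NEST}
\text{any element of }\mathcal{B}_t\text{ of date at most }t_1\text{ belongs to }\mathcal{B}_{t_1}.
\end{equation}

The hyperplane $\{\ell_t=0\}$ and the polytope $P(\mathcal{B}_u\cup\{\ell_{u+1},\dots,\ell_{t-1}\})$ depend only on $s_1\dots s_{t-1}$. Select, by a fixed rule, one of the two signs whose side of the hyperplane contains at most half of the volume of the polytope. We say that step $t$ is \emph{light} if $s_t$ is this sign. As in the halving algorithm \cite{Li}, the sequence is determined by the set of its light steps. Moreover, $\lceil\log_2(2\Gamma)\rceil$ light steps force an update. Let $\nu=\lfloor n^{c_0}\rfloor$. We are going to prove that the number $U$ of updates satisfies
\begin{equation}\label{GOAL}
U\leq2(2d+1)^{d(d+1)+1}\,n/\nu.
\end{equation}
It follows that at most $(n+1)^{Cn/\nu}\leq\exp(Cn^{1-c_0/2})$ sequences are realized, which is the theorem. From now on, we suppose that \eqref{GOAL} fails.

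{\bf 2) A formula for the volume.} Let $t$ be an update. The polytope $P(\mathcal{B}_t)$ has a finite positive volume, so it is bounded. Choose $d+1$ of its vertices $v_0,\dots,v_d$ spanning a simplex of maximal volume. The barycentric coordinates of any point of the polytope lie in $[-1,1]$. Hence the volume of the polytope is between $1$ and $2^dd!$ times that of the simplex.

Each $v_j$ is the common zero of $d$ functions of $\mathcal{B}_t$ whose gradients have a determinant $\Delta_j\neq0$. The signed maximal minors of the $d\times(d+1)$ matrix of their coefficients form the vector $\hat v_j=\pm\Delta_j\,(1,v_j)$. Therefore, up to a factor bounded in terms of $d$, the volume of $P(\mathcal{B}_t)$ is equal to
\begin{equation}\label{VOL}
\frac{|\det(\hat v_0,\dots,\hat v_d)|}{|\Delta_0\cdots\Delta_d|}.
\end{equation}
This expression has $d(d+1)$ slots, which are filled with elements of $\mathcal{B}_t$, possibly repeated. The determinant in the numerator is multilinear in these functions. The product in the denominator is multilinear in their gradients.

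{\bf 3) Young and old functions.} Let $\mu_j=\nu^{R^j}$ for $0\leq j\leq2d+1$, so that $\mu_{2d+1}\leq n$. The \emph{age} of an element of $\mathcal{B}_t$ is $t$ minus its date. As $\#\mathcal{B}_t\leq2d$, for each update $t$ there is $j\leq2d$ such that no age lies in $[\mu_j,\mu_{j+1})$. Fix a value of $j$ which works for at least $U/(2d+1)$ updates, and let $\mu=\mu_j$. At these updates, each function is either \emph{young}, of age less than $\mu$, or \emph{old}, of age at least $\mu^R$. The elements of $\mathcal{B}_0$ are old.

Some window of length $\mu^R$ contains at least $U\mu^R/(2n(2d+1))$ of these updates. Let $t_1$ be the first of them. By \eqref{NEST}, the old functions of all these updates belong to $\mathcal{B}_{t_1}$. Record, for each slot of \eqref{VOL}, either that its function is young, or which element of $\mathcal{B}_{t_1}$ it is. There are at most $(2d+1)^{d(d+1)}$ possible records. Since \eqref{GOAL} fails, the same record is shared by a set $T$ of at least $\mu^R/\nu\geq\mu^R/\mu$ updates of the window.

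Let $k$ be the number of young slots of this record, and let $V$ be the space of the affine functions on $\R^d$. For $t\in T$, let $w_t\in V^{\otimes k}$ be the tensor product of the functions in the young slots, and let $w'_t\in(\R^d)^{\otimes k}$ be the tensor product of their gradients. Both spaces have dimension at most $D$. The old functions being fixed, there are two linear forms $y$ and $y'$, independent of $t$, such that
\begin{equation}\label{RATIO}
C^{-1}\vol P(\mathcal{B}_t)\leq\frac{|y(w_t)|}{|y'(w'_t)|}\leq C\vol P(\mathcal{B}_t)\qquad\forall\,t\in T,
\end{equation}
with $y(w_t)\neq0$ and $y'(w_t')\neq0$.

{\bf 4) Both sequences have few scales.} Endow $V$ with the norms
\[
\|\ell\|_t^2=|\nabla\ell|^2+\rho_t^2\,\ell(0)^2,
\]
and $V^{\otimes k}$ with the associated Euclidean tensor norms. They are non-increasing in $t$, because $r_i\leq1$. Endow $(\R^d)^{\otimes k}$ with its usual norm, for every $t$.

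Let $\Psi_t\ell=\rho_t\,\ell\circ g_t^{-1}$, and let $\rho_tM$ be the linear part of $g_t$. Then
\[
\nabla(\Psi_t\ell)=(M^{-1})^{\mathsf T}\nabla\ell\qquad\text{and}\qquad(\Psi_t\ell)(g_t(0))=\rho_t\,\ell(0).
\]
By weak conformality, $\|M\|$, $\|M^{-1}\|$ and $|g_t(0)|$ are at most $n^C$. Hence $\|\ell\|_t$ is within a factor $n^C$ of the Euclidean norm of the coefficients of $\Psi_t\ell$. Likewise, $|\nabla\ell|$ is within a factor $n^C$ of $|\nabla(\Psi_t\ell)|$.

Let $\theta$ be the list of the $r_i^{\pm1}$, of the entries of the $M_i^{\pm1}$ and of the $b_i$, and of the coefficients of the tests. It generates a field of transcendence degree $\tau$. Take $m\geq\mu$ and $\{t,s\}\cup S$ as in \eqref{FEW}. Any young function $\ell_u$ involved satisfies $|u-t|\leq2m$, and
\[
\Psi_t\ell_u=\pm(\rho_t/\rho_u)\,\phi_u\circ g_u\circ g_t^{-1}.
\]
The map $g_u\circ g_t^{-1}$ is a composition of at most $2m$ maps $f_i^{\pm1}$. So the coefficients of $\Psi_t\ell_u$ are values at $\theta$ of integer polynomials of degree at most $Cm$ and length at most $e^{Cm}$.

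After replacing $S$ by a subset which gives a basis of the span, the squared distance in \eqref{FEW} is a quotient of two Gram determinants of order at most $D$. Up to a factor $n^C$, we can compute it with the coefficients of the images by $\Psi_t^{\otimes k}$. The two determinants are then again values at $\theta$ of integer polynomials of degree at most $Cm$ and length at most $e^{Cm}$. By Lemma \ref{SCALES}, the numbers \eqref{FEW} are covered by $Cm^{4\tau+2}\log n$ unit intervals. This is at most $m^A$ for large $n$, because $m\geq\nu$. Thus $(w_t)$ has few scales from $\mu$. The same argument applies to $(w'_t)$.

{\bf 5) Conclusion.} We apply Lemma \ref{KEY} to $(w_t)$, $y$, $\mu$ and $q$. We obtain $m\geq\mu$ and a set $T'\subset T$ which contains a proportion at least $m^{-a}$ of a window of length $m^q\leq n$. Along $T'$, the quantity $|y(w_t)|$ is non-decreasing up to a factor $n^C$.

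Let $\mu'=m^a$ and $q'=a+1$, so that $m^q=(\mu')^{(q')^D}$. We apply the last assertion of Lemma \ref{KEY} to $(w'_t)_{t\in T'}$, $y'$, $\mu'$ and $q'$. As $q'-A-3=1$, we obtain a set $T''\subset T'$ with at least $\mu'\geq\nu$ elements, along which $|y'(w'_t)|$ is non-increasing up to a factor $n^C$.

Let $t$ and $t'$ be the first and the last elements of $T''$. By \eqref{RATIO} and \eqref{HALF},
\[
n^{-C}\leq\frac{\vol P(\mathcal{B}_{t'})}{\vol P(\mathcal{B}_t)}\leq2^{1-\nu}.
\]
This is impossible for large $n$, which proves \eqref{GOAL}.\qed

\subsection{Proof of Theorem \ref{LOW}}\label{PROOFLOW}

Here $C$ denotes absolute constants, and $C_\kappa$ constants depending only on $\kappa$. The construction uses nested commutators, as in the Solovay--Kitaev algorithm \cite{DN}, and a counter machine \cite{Mi}.

{\bf 1) A binary search.} Let $L=2^h$, let $\sigma>0$, and let $\sigma_j=\sigma^{(L+1)^j}$ for $j\geq1$. The symbol $o(1)$ refers to $\sigma\to0$ with $L$ fixed. Let $\mathbf{a}\in\{\mathbf{i},\mathbf{j},\mathbf{k}\}$ be a quaternion unit, and let $u$ be a list of elements of $\{1,\dots,\kappa\}$ whose length is a power of $2$. We define a unit quaternion $W_{\mathbf a}(u)$ by
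\[
W_{\mathbf a}(j)=\exp(\sigma_j\mathbf{a})\qquad\text{and}\qquad W_{\mathbf a}(u'u'')=[W_{\mathbf b}(u'),W_{\mathbf c}(u'')],
\]
where $u'$ and $u''$ are the two halves of the list and $(\mathbf{a},\mathbf{b},\mathbf{c})$ is a cyclic permutation of $(\mathbf{i},\mathbf{j},\mathbf{k})$. We have $[x,x']=1+(xx'-x'x)x^{-1}x'^{-1}$ and $\mathbf{bc}-\mathbf{cb}=2\mathbf{a}$. By induction, a list of length $L$ satisfies
\[
W_{\mathbf a}(u)=1+2^{L-1}\sigma_{u_1}\cdots\sigma_{u_L}\,(\mathbf{a}+o(1)).
\]
A non-decreasing list is given by its multiplicities $k_1,\dots,k_\kappa$, and there are $M=\binom{L+\kappa-1}{\kappa-1}$ such lists. The exponent of $\sigma$ in the above product is $\sum_jk_j(L+1)^j$. It is strictly increasing for the lexicographic order on $(k_\kappa,\dots,k_1)$. Let $W_1,\dots,W_M$ be the quaternions $W_{\mathbf k}(u)$ in this order. Then
\[
W_l^{\pm1}=1\pm\epsilon_l\,(\mathbf{k}+o(1)),\qquad\text{with }\epsilon_l>0\text{ and }\epsilon_{l+1}=o(\epsilon_l).
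\]
The search acts on a quaternion $z$. For $l=1,\dots,M$, it reads the sign $e_l$ of the $\mathbf{k}$-coordinate of $z$, and replaces $z$ by $W_l^{-e_l}z$. If $\sigma$ is small, all the $2^M$ sequences of signs occur. Indeed, start from $z=W_1^{e_1}\cdots W_M^{e_M}$. By induction, at stage $l$ we have $z=W_l^{e_l}\cdots W_M^{e_M}=1+e_l\epsilon_l(\mathbf{k}+o(1))$, and the sign read is $e_l$.

{\bf 2) A counter machine.} A counter machine is a finite program which increments, decrements and tests for zero finitely many non-negative integer counters. We also allow it to read the above sign, and to multiply $z$ on the left by $\exp(\pm\sigma_j\mathbf{a})$.

The search is performed by such a machine, independent of $L$ and $\sigma$, which receives $L$ in a counter and keeps the multiplicities in $\kappa$ other counters. Indeed, $W_l^{\pm1}$ is a product of $4^h=L^2$ factors $\exp(\pm\sigma_j\mathbf{a})$. The digits in base $4$ of the rank of a factor tell which of the four terms of the commutator is followed at each level. They thus determine its sign, its unit $\mathbf{a}$ and its position in the list, and $j$ is then found by adding multiplicities. This computation, and the passage to the next list, only need elementary arithmetic on integers at most $L^2$, with a bounded number of auxiliary counters. So the machine has $r$ counters, where $\kappa\leq r\leq\kappa+C$. Their values are at most $L^2$, and it stops after at most $C_\kappa ML^C$ steps.

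{\bf 3) Simulation with twelve coordinates.} Consider a quaternion $z$ and four complex numbers $x_1,x_2,\zeta_+,\zeta_-$, that is, a point of $\R^{12}$. Given $\theta=(\theta_0,\dots,\theta_r)\in\R^{r+1}$, we allow the following \emph{elementary instructions}:
\begin{itemize}
\item multiply $z$ on the left by $\exp(\pm\theta_j\mathbf{a})$, or multiply $x_1$ or $x_2$ by $e^{\pm i\theta_j}$;
\item multiply both $\zeta_+$ and $\zeta_-$ by $e^{i\theta_0}$;
\item branch according to the sign of one of the twelve coordinates.
\end{itemize}
Suppose that, for an odd prime $m$ and integers $a_j$ such that $m$ does not divide $a_0$,
\begin{equation}\label{THETA}
\theta_0=2\pi a_0/m\qquad\text{and}\qquad\theta_j=(2\pi a_j+\sigma_j)/m\quad\text{for }1\leq j\leq r.
\end{equation}
We take $\sigma$ small, then $\delta>0$ much smaller than $\sigma_r$ and $1/m$, and we start with $\zeta_\pm=e^{\pm i\delta}$. After $l$ instructions of the second kind, we have $\operatorname{Im}\zeta_+>0>\operatorname{Im}\zeta_-$ if and only if $m$ divides $l$. A loop which is independent of $m$ can therefore repeat an instruction of the first kind exactly $m$ times. In this way, in $O(m)$ steps, we can multiply $z$ by $\exp(\pm\sigma_j\mathbf{a})$, or turn $x_1$ or $x_2$ by the angle $\pm\sigma_j$.

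The values $n_1,\dots,n_r$ of the counters are represented by two numbers $x_1,x_2$ of modulus $1$ with
\[
\arg x_1=\delta+\sum_{j=1}^rn_j\sigma_j\qquad\text{and}\qquad\arg x_2=\delta.
\]
Increments and decrements are single turns. Since $\sigma_{j+1}=o(\sigma_j)$, the leading digit can be extracted. Namely, suppose that $n_1,\dots,n_{j-1}$ have been removed from $x_1$. Turn $x_1$ repeatedly by $-\sigma_j$ until $\operatorname{Im}x_1<0$, and undo the last turn. Exactly $n_j$ turns leave $\operatorname{Im}x_1>0$, and after each of them we can turn $x_2$ by $\sigma_{r+1-j}$. This moves the digit $n_j$ to $x_2$, where it becomes the leading one.

To test whether $n_j=0$, we move $n_1,\dots,n_{j-1}$ to $x_2$. We then check whether a turn by $-\sigma_j$ makes $\operatorname{Im}x_1$ negative, and undo this turn. Finally we move the digits back by the same procedure, in the reverse order. This takes at most $C_\kappa mL^2$ steps.

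We have obtained a finite program of elementary instructions, which does not depend on $L$, $m$ or $\theta$. When \eqref{THETA} holds with $\sigma$ small enough, it performs the search in at most $C_\kappa mML^{C_1}$ steps, for an absolute integer $C_1$. None of the coordinates that it tests is zero.

{\bf 4) The map.} Associate with each line of the program a cube $b+(-2,2)^{12}$, with $b\in\Z^{12}$, these cubes having disjoint closures. If the line applies an orthogonal map $O$, and the next line has centre $b'$, let
\[
f_\theta(b+v)=b'+\lambda Ov.
\]
If the line is a branching, cut its cube in two along the hyperplane where the tested coordinate of $v$ vanishes. On each half, let $f_\theta(b+v)=b'+\lambda v$, where $b'$ is the centre of the corresponding next line. The final line applies the identity and is its own successor. Let $X$ be a cube centred at $0$ which contains the balls of radius $7$ around all the centres. The interior of the rest of $X$ is one more piece, on which $f_\theta(x)=\lambda x$.

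The map $f_\theta$ sends $X$ into itself, its branches are similarities of ratio $\lambda$, and $\tau\leq r+2$. Its pieces do not depend on $\theta$. Along the runs described above, the five registers have modulus $1$, and the factor $\lambda^t$ changes no sign. So these runs are orbits of $f_\theta$ which stay in the pieces, and different sequences $(e_l)$ give different itineraries.

{\bf 5) Choice of the parameters.} Let $C_0$ be an absolute constant such that $C_0\geq3(C_1+2)$ and $r+2\leq\kappa+C_0$. For $n_0\geq1$, let $\mathcal{U}_{n_0}$ be the set of the $\theta$ such that the complexity of $f_\theta$ satisfies $p(n)>\exp(n^{1-C_0/\kappa})$ for some $n\geq n_0$. This set is open, since the itinerary of length $n$ of a given point persists under small changes of $\theta$.

It is also dense. Indeed, the points $2\pi(a_0,\dots,a_r)/m$ considered in \eqref{THETA} are dense. Fix one of them, and take $L$ so large that $L\geq C_\kappa m$ and $M\geq L^{\kappa-2}$. Let $n=ML^{C_1+1}$. For all small $\sigma$, the parameter \eqref{THETA} satisfies $p(n)\geq2^M$. Moreover
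\[
M\geq n^{1-(C_1+1)/(\kappa-2)}\geq n^{1/\kappa}\,n^{1-C_0/\kappa},
\]
so this parameter belongs to $\mathcal{U}_{n_0}$ if $L$ is large. By Baire's theorem, some $\theta$ belongs to all the sets $\mathcal{U}_{n_0}$.\qed

\subsection{Proof of Theorem \ref{DIM}}\label{PROOFDIM}

Let $d'=\max\{d-2,0\}$. Let $G$ be the set of the points of $X$ which are not sent to a wall by any finite composition of branches, the identity included. This set is invariant by $f$, contained in the pieces, and dense in every cylinder. Thus $\Lambda\subset\overline{f^n(G)}$ for all $n$.

Fix $L\geq1$. Let $\mathcal{H}$ be the finite set of the preimages of the walls by the compositions of fewer than $L$ branches. Two points of $G$ which are not separated by a hyperplane of $\mathcal{H}$ have the same itinerary of length $L$. Let $Z$ be the union of the intersections of two distinct hyperplanes of $\mathcal{H}$. It is a finite union of affine subspaces of dimension $d-2$, possibly empty. There are $K,\eta>0$ such that any ball of radius $r\leq\eta$ which meets two hyperplanes of $\mathcal{H}$ has its centre within distance $Kr$ of $Z$. Consequently, if $Y\subset G$ has diameter at most $r\leq\eta$ and contains a point at distance more than $Kr$ from $Z$, then the points of $Y$ have at most two itineraries of length $L$.

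Let $r_j=\eta\lambda^{jL}$ and $k\geq1$. For $x\in G$, let $x_j=f^{jL}(x)$. Let $j(x)$ be the largest $j<k$ such that $\dist(x_j,Z)\leq Kr_j$, with $j(x)=0$ if there is none. Fix $j$, and consider the points $x$ such that $j(x)=j$. Their images $x_j$ can be split into at most $Cr_j^{-d'}$ sets of diameter at most $r_j$, where $C$ does not depend on $j$ or $k$. Splitting each of them according to the next $L$ symbols, we divide the points $x_{j+1}$ into at most $CN^Lr_j^{-d'}$ sets of diameter at most $r_{j+1}$. By the definition of $j(x)$, each subsequent block of $L$ iterations at most doubles the number of sets, and it multiplies their diameter by at most $\lambda^L$.

Summing over $j$, we see that $f^{kL}(G)$, and therefore $\Lambda$, is covered by $CN^Lk\,2^kr_k^{-d'}$ sets of diameter at most $r_k$. The upper box dimension of $\Lambda$ is thus at most
\[
d'+\frac{\log2}{L\log(1/\lambda)},
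\]
and $L$ is arbitrary. Finally, a set of box dimension less than $1$ is totally disconnected.\qed

\begin{thebibliography}{99}
\bibitem{BKP} I. B\'ar\'any, M. Katchalski and J. Pach, \emph{Quantitative Helly-type theorems}, Proc. Amer. Math. Soc. 86 (1982), 109--114.
\bibitem{Be} N. B\'edaride, \emph{Entropy of polyhedral billiard}, Discrete Contin. Dyn. Syst. 19 (2007), 89--102.
\bibitem{Bu} J. Buzzi, \emph{Piecewise isometries have zero topological entropy}, Ergodic Theory Dynam. Systems 21 (2001), 1371--1377.
\bibitem{CV} A. E. Calder\'on and E. Villar-Sep\'ulveda, \emph{Piecewise contracting maps on the interval: Hausdorff dimension, entropy and attractors}, arXiv:2309.09154.
\bibitem{CGM} E. Catsigeras, P. Guiraud and A. Meyroneinc, \emph{Complexity of injective piecewise contracting interval maps}, Ergodic Theory Dynam. Systems 40 (2020), 64--88.
\bibitem{CGMU} E. Catsigeras, P. Guiraud, A. Meyroneinc and E. Ugalde, \emph{On the asymptotic properties of piecewise contracting maps}, arXiv:1108.1501.
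\bibitem{CFLM} R. Coutinho, B. Fernandez, R. Lima and A. Meyroneinc, \emph{Discrete time piecewise affine models of genetic regulatory networks}, J. Math. Biol. 52 (2006), 524--570.
\bibitem{DN} C. M. Dawson and M. A. Nielsen, \emph{The Solovay--Kitaev algorithm}, Quantum Inf. Comput. 6 (2006), 81--95.
\bibitem{GP} J. P. Gaiv\~ao and B. Pires, \emph{Multi-dimensional piecewise contractions are asymptotically periodic}, arXiv:2405.08444.
\bibitem{GH} E. Gutkin and N. Haydn, \emph{Topological entropy of generalized polygon exchanges}, Bull. Amer. Math. Soc. 32 (1995), 50--56.
\bibitem{JL} S. Jain and C. Liverani, \emph{Piecewise contractions}, arXiv:2404.02371.
\bibitem{K1} A. Katok, \emph{The growth rate for the number of singular and periodic orbits for a polygonal billiard}, Comm. Math. Phys. 111 (1987), 151--160.
\bibitem{K2} A. Katok, \emph{Five most resistant problems in dynamics}, lecture notes, Problem 3.
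\bibitem{KNT} T. Kr\"uger, A. Nogueira and S. Troubetzkoy, \emph{On the complexity of polygonal billiards}, arXiv:2312.04133.
\bibitem{KR1} B. Kruglikov and M. Rypdal, \emph{A piece-wise affine contracting map with positive entropy}, arXiv:math/0504187.
\bibitem{KR2} B. Kruglikov and M. Rypdal, \emph{Entropy via multiplicity}, arXiv:math/0505019.
\bibitem{LU} R. Lima and E. Ugalde, \emph{Dynamical complexity of discrete-time regulatory networks}, Nonlinearity 19 (2006), 237--259.
\bibitem{Li} N. Littlestone, \emph{Learning quickly when irrelevant attributes abound: a new linear-threshold algorithm}, Machine Learning 2 (1988), 285--318.
\bibitem{Mi} M. Minsky, \emph{Computation: Finite and Infinite Machines}, Prentice-Hall, 1967.
\bibitem{NPR} A. Nogueira, B. Pires and R. A. Rosales, \emph{Piecewise contractions defined by iterated function systems}, arXiv:1408.1663.
\bibitem{S1} D. Scheglov, \emph{Growth of periodic orbits and generalized diagonals for typical triangle billiards}, arXiv:1202.1244.
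\bibitem{S2} D. Scheglov, \emph{Complexity growth of a typical triangular billiard is weakly exponential}, arXiv:1208.4679.
\end{thebibliography}

\end{document}
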